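\documentclass[11pt]{article}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{theorem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\sa}{\sqrt{\alpha}\,}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}

\begin{document}

\title{Merging and splitting of regular patches\\ for the generalized SQG equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We study patches for the generalized surface quasi-geostrophic equation in the whole plane, with a small positive exponent $\al$, and prove that they can change topology. Two disjoint regular patches can collide in finite time and continue as a single regular patch, and a regular patch can split in two. More generally, the times of contact can form any closed set, and one or two components can be prescribed on each complementary interval.
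\end{abstract}

\section{Introduction}

We consider sharp interfaces carried by an incompressible flow in the plane, and we ask whether the regions they enclose can change their topology. The model is the generalized surface quasi-geostrophic (gSQG) equation, with no boundary, force, viscosity or surface tension.

Identifying $\R^2$ with $\C$, the scalar $\theta$ and the velocity $u$ satisfy
\begin{equation}\label{gsqg}
\theta_t+\nabla\cdot(u\theta)=0,\qquad
u(z,t)=\frac{\al}{2}\int_{\R^2}\frac{i(z-y)}{|z-y|^{2+\al}}\,\theta(y,t)\,dy .
\end{equation}
Up to a constant factor $u=\nabla^\perp(-\Delta)^{\al/2-1}\theta$, so $\al=0$ corresponds to the 2D Euler equation and $\al=1$ to SQG. We work with $0<\al<1$. A patch is a distributional solution $\theta=\mathbf 1_{\Omega(t)}$ which is continuous in time with values in $L^1$. It is an $H^k$ patch on a time interval if $\partial\Omega(t)$ consists of disjoint simple closed curves, locally bounded in $H^k$, which move with the normal velocity of the fluid. Local existence goes back to \cite{Rodrigo} and \cite{Gancedo}. For $0<\al<1$, an initial patch with $H^3$ boundary generates a unique local $H^3$ patch \cite{KYZ}.

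For $\al=0$ the flow is a homeomorphism and the boundary stays regular for all time \cite{Chemin}, \cite{BC}, so the topology never changes. For more singular velocities much of the literature is devoted to excluding contact. C\'ordoba and Gancedo \cite{CG} showed that regular interfaces in the multi-phase Muskat problem cannot collapse on an open set (a squirt singularity), and they singled out SQG patches as a case beyond their method. The underlying volume argument \cite{CF} needs only a bounded velocity, so it also excludes squirts for \eqref{gsqg} when $\al<1$. Contact at a point is excluded as long as the curves stay regular; see \cite{GS}, \cite{KL} and \cite{JZ1}. On the other hand, the simulations of C\'ordoba, Fontelos, Mancho and Rodrigo \cite{CFMR} show two patches which touch and form corners at the same time. Singularities have been proved for patches that touch the boundary of a half-plane \cite{KRYZ}, \cite{GP}, \cite{Zlatos}, and for patches in the plane that touch each other from the start \cite{JZ2}. G\'omez-Serrano and Pasquariello \cite{GSP} have constructed self-similar interfaces which form a corner for $\al=7/4$. These results concern the approach to a singularity. They leave open whether a patch can pass through a collision and come out regular, with a different topology.

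We show that it can, and that the whole history of contacts can be prescribed. Fix $k$, let $\al>0$ be small, and let $g$ be any smooth function on $[0,1]$. Theorem \ref{main} gives a patch solution on $[0,1]$ which consists of
\begin{itemize}
\item two disjoint $H^k$ patches when $g(t)>0$;
\item one simply connected $H^k$ patch when $g(t)<0$;
\item two patches that meet at one point, with right-angle corners, when $g(t)=0$.
\end{itemize}
The choice $g=\frac12-t$ produces a merger and $g=t-\frac12$ a splitting. Other choices produce infinitely many reconnections in finite time, or a Cantor set of singular times. Area and energy are conserved throughout.

The mechanism is the following. Two opposite quadrants filled with $\theta=1$ form a stationary solution, the analogue of the cross of Bahouri and Chemin \cite{BaCh}. For small $\al$ its velocity is close to the saddle $|z|^{-\al}\bar z$, which brings particles to the origin in finite time. An edge that arrives slightly to one side of the separatrix turns to that side and joins the outgoing edge there. If the arriving edge crosses the separatrix, the edges are reconnected. The difficulty is that the patch itself creates the saddle, and that incoming edges are unstable forward in time while outgoing edges are unstable backward in time. For this reason we do not solve an initial value problem. We solve on the whole space-time surface at once, across the singular times, and read off the initial datum afterwards.

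Several ingredients have precedents. Denisov \cite{Denisov} used the same geometry to make two Euler patches approach each other in infinite time under an exterior strain. The dominance of the strain generated by larger scales appears in \cite{KS}, in the study of corners in \cite{EJ}, and, with a small exponent as parameter, in \cite{Elgindi}. Stationary Euler flows near the cross are constructed in \cite{EH}, and stationary gSQG corners are discussed in \cite{JJ}. Our linear problem is solved by duality, following Friedrichs \cite{Friedrichs}.

Let us also state the limits of the result. The admissible range of $\al$ depends on $k$, so we obtain neither $C^\infty$ boundaries nor the case $\al=1$. The initial data are special, and we do not claim that the continuation past a collision is unique.

In section 2 we write the contour equation in logarithmic variables, state the main estimate for the velocity, and construct stationary profiles. In section 3 we state and prove the theorem. The estimate for the velocity is proved in section 4.

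\section{The evolution equation of the moving boundary}

Throughout, $k\ge4$ is a fixed integer and $\al$ is small depending on $k$. The letter $C$, and the constants implicit in $O(\cdot)$, $\lesssim$ and $\simeq$, depend only on $k$ unless we say otherwise.

We look for patches with $\Omega=-\Omega$. If $0\notin\partial\Omega$, we write $\partial\Omega=\Gamma\cup(-\Gamma)$, where $\Gamma$ is one of two closed curves or one half of a single closed curve. Let $Z(\xi)$ parametrize $\Gamma$, with $\Omega$ on its left. Green's formula gives
$$
u(z)=\frac12\int\big(|z-Z(y)|^{-\al}-|z+Z(y)|^{-\al}\big)Z'(y)\,dy .
$$
Put $Z=e^{w}$, with $w$ defined modulo $i\pi$, and $q=w'$. Then $u(Z)/Z$ equals
\begin{gather*}
U[w](\xi)=e^{-\al\re w(\xi)}\int G\big(w(y)-w(\xi)\big)\,q(y)\,dy,\\
G(\delta)=\tfrac12e^{\delta}\big(|1-e^\delta|^{-\al}-|1+e^\delta|^{-\al}\big).
\end{gather*}
The kernel $G$ is $i\pi$-periodic. Only the normal velocity matters, so the contour equation is
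\begin{equation}\label{contour}
\im(\bar q\,w_t)=N[w],\qquad N[w]=\im\big(\bar q\,U[w]\big).
\end{equation}

\medskip\noindent\textbf{Reference curves.} The hyperbolas $h_\pm(\xi)=\log(e^\xi\pm ie^{-\xi})$ satisfy
$$
h_\pm'=e^{-2i\im h_\pm}=\tanh2\xi\mp i\sech2\xi .
$$
The plus sign describes two separate regions in the first and third quadrants. The minus sign describes one region that joins those quadrants through a neck. A \emph{profile} is a function $w^\pm:\R\to\C$ such that
\begin{equation}\label{profile}
w^\pm(-\xi)=\overline{w^\pm(\xi)}\pm\frac{i\pi}2,\qquad
|\partial^j(w^\pm-h_\pm)|\le\sa e^{-|\xi|/2}\quad(0\le j\le k+3).
\end{equation}

To close a profile, fix a smooth injective curve $c:\R\to\{0\le\im z\le\pi/2\}$ with $|c'|=1$, $c(x)=x$ for $x\le-2$, and $c(-x)=\overline{c(x)}+i\pi/2$. Thus $e^c$ leaves the origin along the real axis and returns along the imaginary axis. For $L\ge1/\al$ let $I=\R/2L\Z$. On $I$ we use the coordinate $\xi\in[-L,L]$ and also $x=\xi-L\operatorname{sgn}\xi$. Define
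\begin{equation}\label{ref}
w_0=\beta(x)\big(w^\pm(\xi)-L\big)+\big(1-\beta(x)\big)c(x),
\end{equation}
where $\beta$ is a fixed even cutoff with $\beta=0$ for $|x|\le3$ and $\beta=1$ for $|x|\ge4$. On the overlap we choose the branches modulo $i\pi$ for which the two curves are $O(\sqrt\al)$ apart. We call $\{|x|\le5\}$ the outer zone and its complement the inner zone. We also allow the case $I=\R$, $w_0=h_+$, in which there is no outer zone.

Set
$$
q_0=w_0',\qquad \tau=\re q_0,\qquad \sigma=e^{-\al\re w_0}.
$$
Then $\sigma$ is even in $\xi$, $\tau$ is odd, and
\begin{equation}\label{sigma}
\sigma'=-\al\tau\sigma,\qquad \frac{\sigma(y)}{\sigma(\xi)}=(1+O(\al))\,e^{-\al(|y|-|\xi|)} .
\end{equation}
On the circle $\sigma\simeq e^{\al|x|}$. We have $|q_0|=1+O(\sqrt\al)$ everywhere, and
\begin{equation}\label{inner}
q_0=h_\pm'+O(\sqrt\al),\qquad e^{-2i\im w_0}=q_0+O(\sqrt\al)\qquad\text{in the inner zone}.
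\end{equation}
These three relations can be differentiated $k+2$ times.

\medskip\noindent\textbf{Perturbations.} Let $f_e$ and $f_o$ denote the even and odd parts of $f$ in $\xi$. For a real function $\eta$ on $I$ we consider the curve
\begin{equation}\label{ansatz}
w=w_0+iq_0\eta+i\omega,\qquad \omega'=-\al\eta_o,\quad \omega=0\ \text{ at }x=0 .
\end{equation}
On the line we only allow even $\eta$, and $\omega=0$. The function $\eta$ is a normal displacement. The even function $\omega$ is a rotation that varies slowly with the scale. Rotating the edges rotates the saddle at all smaller scales, and this effect is not small; $\omega$ is chosen to cancel it.

We measure $\eta$ by
\begin{gather*}
[\eta](\xi)=\|\eta\|_{H^k(\xi-1,\xi+1)}+\|\eta\|_{H^k(-\xi-1,-\xi+1)},\\
\cM f(\xi)=\int_I\Big(e^{-||y|-|\xi||}+\al e^{-\al(|y|-|\xi|)}\mathbf 1_{|y|>|\xi|}\Big)f(y)\,dy .
\end{gather*}
Note that $[\eta]\lesssim\cM[\eta]$. By \eqref{sigma} and Young's inequality,
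\begin{equation}\label{M}
\cM1\lesssim1,\qquad \cM e^{-|\xi|/2}\lesssim e^{-|\xi|/2},\qquad
\|\sigma^{3/4}\cM[\eta]\|_{L^2}\lesssim\|\sigma^{3/4}\eta\|_{H^k}.
\end{equation}
We write $f=O_j(F)$ if $\|f\|_{H^j(\xi-1/4,\xi+1/4)}\le CF(\xi)$ for every $\xi$.

Fix an even cutoff $\chi$, equal to $1$ near $0$ and supported in $[-\frac12,\frac12]$, and put
$$
\ell(r)=|r|^{-\al}-1,\qquad \cT f=\partial\big((\chi\ell)*f\big).
$$
The operator $\cT$ is skew-adjoint, and
\begin{equation}\label{ell}
\|\chi\ell\|_{L^1}+\|r(\chi\ell)'\|_{L^1}\lesssim\al .
\end{equation}

\begin{lemma}\label{velocity}
Let $w$ be given by \eqref{ansatz}, with $[\eta]\le\sqrt\al$ and $|\omega|\le\sqrt\al$. Put
$$
A=\re(\bar qq_0),\qquad B=\tfrac12e^{-\al\re w}|q|^{-\al},\qquad \cE=\sa\sigma\cM[\eta]+1 .
$$
When $I=\R$, the summand $1$ is omitted here and in (a). Then:
\begin{itemize}
\item[(a)] $U[w]-\sigma q_0$ and its first derivative are $O(\sa\sigma+1)$.
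\item[(b)] $N[w]-N[w_0]=-\sigma(\eta'+2\tau\eta)+O_{k-1}(\cE)$.
\item[(c)] $\partial^k\big(N[w]-N[w_0]+2\sigma\tau\eta\big)=-\re(\bar q_0U[w])\,\partial^{k+1}\eta+AB\,\cT\partial^k\eta+O_0(\cE)$.
\item[(d)] On the line, $N[h_+]=O_k(\al\sigma e^{-|\xi|})$. On the circle, $N[w_0]=O_k(1)$ provided that $N[w^\pm]=0$.
\end{itemize}
\end{lemma}

The proof is given in section 4. Its first consequence is that both hyperbolas can be corrected to stationary solutions.

\begin{lemma}\label{steady}
There are profiles $w^+$ and $w^-$ with $N[w^\pm]=0$.
\end{lemma}

Proof: We apply Lemma \ref{velocity} on the line, with $k+4$ in place of $k$. Let $\mathcal K$ be the set of even $\eta$ with $[\eta]\le\al^{3/4}e^{-|\xi|/2}$. It is convex, and compact in $C^2_{loc}$. For $\eta\in\mathcal K$ the curve $w=h_++ih_+'\eta$ has the symmetry in \eqref{profile}, so $N[w]$ is odd. By (b), (d) and \eqref{M}, the odd function
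$$
S(\eta)=\sigma^{-1}N[w]+\eta'+2\tanh(2\xi)\,\eta
$$
is $O_{k+3}(\al e^{-|\xi|/2})$. Therefore
$$
\eta\longmapsto\sech(2\xi)\int_0^\xi\cosh(2y)\,S(\eta)(y)\,dy
$$
maps $\mathcal K$ into itself. The map is continuous by dominated convergence, so it has a fixed point by the Schauder--Tychonoff theorem. At the fixed point $N[w]=0$, and \eqref{profile} follows from Sobolev embedding. We take $w^+=w$ and $w^-=\bar w$; note that $N[\bar w]=-N[w]$. \hfill$\square$

\medskip
From now on \eqref{ref} is built with these two profiles. They have the same asymptotes modulo $i\pi$, which is what allows us to pass from one to the other.

\section{Change of topology for small $\al$}

This section contains the main result. By the energy of a patch we mean $\int_\Omega\int_\Omega|z-y|^{-\al}dy\,dz$.

\begin{thm}\label{main}
For every integer $k\ge4$ there is $\al_k>0$ with the following property. Let $0<\al<\al_k$ and $g\in C^\infty([0,1])$. Then there is a patch solution $\mathbf 1_{\Omega(t)}$ of \eqref{gsqg} on $[0,1]$, with $\Omega(t)=-\Omega(t)$ bounded and of constant area and energy, such that:
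\begin{itemize}
\item[(i)] If $g(t)>0$, then $\Omega(t)$ is the union of two Jordan domains with $H^k$ boundaries and disjoint closures.
\item[(ii)] If $g(t)<0$, then $\Omega(t)$ is a single Jordan domain with $H^k$ boundary.
\item[(iii)] If $g(t)=0$, then $\Omega(t)$ is the union of two Jordan domains whose closures meet only at the origin. There the boundary consists of two $C^1$ arcs crossing at a right angle, and elsewhere it is locally $H^k$.
\end{itemize}
On each interval where $g\ne0$ the solution is an $H^k$ patch. On the set $\{g\neq0\}$, with constants independent of $t$,
$$
\operatorname{dist}(0,\partial\Omega(t))\simeq|g(t)|^{4/\al},\qquad
\max_{\partial\Omega(t)}|\mathrm{curvature}|\simeq|g(t)|^{-4/\al}.
$$
\end{thm}

If $g(0)\neq0$, then up to the first zero of $g$ this is the unique regular evolution of $\Omega(0)$, by \cite{KYZ}. Every closed subset of $[0,1]$ is the zero set of a smooth function whose sign on each complementary interval is chosen at will. Hence every pattern described in the introduction occurs.

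\medskip
Proof: We may assume that $k$ is even. Until the last step we also assume that $g$ has finitely many zeros. The equation is invariant under $\Omega(t)\mapsto T^{-1/\al}\Omega(Tt)$. It is therefore enough to work on a short interval $[0,T]$, with $g$ replaced by $g_T(t)=Tg(t/T)$.

We shall choose a small number $\ep$, then $\al$, and then $T$. Constants $C_\ep$ may depend on $k$ and $\ep$. Constants $C_*$ may also depend on $\al$ and on a bound for $\|g\|_{C^1}$, but not on $T$.

\medskip\noindent\textbf{Step 1. The space-time surface.} Put
$$
L(t)=\frac4\al\log\frac1{|g_T(t)|},\qquad \gamma=\frac{dL}{dt},\qquad\text{so that}\quad|\gamma|\le C_*e^{\al L/4}.
$$
The minimum of $L$ tends to infinity as $T\to0$. When $g_T(t)\ne0$, let $I_t$ and $w_0(\cdot,t)$ be given by \eqref{ref}, with $L=L(t)$ and with the sign of $g_T(t)$. When $g_T(t)=0$, let $I_t$ be the whole $x$-line and $w_0=c(x)$; the function $\omega$ is still defined by \eqref{ansatz}, with parity taken in $x$.

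Let $\Sigma$ be the union of the $I_t$ for $0<t<T$. It is a smooth surface, with chart $(x,t)$ on $\{|x|<L(t)\}$, chart $(\xi,t)$ near $\xi=0$, and measure $dx\,dt=d\xi\,dt$. In particular, $\Sigma$ is connected across the zeros of $g$. Primes and $\partial$ denote derivatives along $I_t$.

Fix a smooth odd function $b$ with $b(\xi)=1$ for $\xi\ge1$, and let
$$
D=\partial_t+\gamma b(\xi)\partial_\xi\qquad\text{in the coordinates }(\xi,t).
$$
Where $|\xi|\ge1$ this is $\partial_t$ at fixed $x$, so $D$ is a smooth vector field on $\Sigma$. It commutes with $\xi\mapsto-\xi$, and $\partial D-D\partial=\gamma b'\partial$.

We have $Dw_0=\beta\gamma\,(b\,(w^\pm)'-1)$. By \eqref{profile}, the functions $Dw_0$ and $Dq_0$, with their first $k$ derivatives, are $O(\mu)$, where
$$
\mu=|\gamma|e^{-|\xi|/2}\le C_*\sigma^{1/4}e^{-|\xi|/4}.
$$
At a fixed $x$, $\mu$ tends to zero as $t$ approaches a zero of $g$. Hence $w_0$ and $q_0$ are $C^1$ on $\Sigma$. For $T$ small,
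\begin{equation}\label{mu}
\mu\le\al\sigma,\qquad \|\sigma^{-1/4}(1+\mu)\|_{L^2(I_t)}\le C_* .
\end{equation}

\medskip\noindent\textbf{Step 2. A closed equation for $\eta$.} In this step and the next, $t$ is not a zero of $g_T$, and
\begin{equation}\label{ball}
\|\sigma^{1/4}\eta\|_{H^k(I_t)}\le\al^{3/4}.
\end{equation}
Since $\|\sigma^{-1/4}\|_{L^2}\lesssim\al^{-1/2}$, the hypotheses of Lemma \ref{velocity} hold.

In \eqref{contour} we may replace $\partial_t$ by $D$, because the difference is tangential. Inserting \eqref{ansatz} gives
\begin{equation}\label{proj}
A\,D\eta+(\re q)\,D\omega=H,\qquad H=N[w]-\im(\bar qW),
\end{equation}
where $W=Dw_0+i\eta Dq_0$. The term $iq_0\eta'$ of $q$ does not contribute to $A$, so
\begin{equation}\label{Aq}
A=1+O_k(\sqrt\al),\qquad \re q=\tau-(\im q_0)\eta'+O_k(\sqrt\al).
\end{equation}

Apply $D$ to $\omega'=-\al\eta_o$ and use \eqref{proj}. The even function $\lambda=D\omega$ must then solve
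\begin{equation}\label{lambda}
\lambda'=\al E\lambda-\al S,\qquad \lambda=0\ \text{ at }x=0,
\end{equation}
with the odd coefficients
$$
E=\Big(\frac{\re q}A\Big)_o,\qquad S=\Big(\frac HA\Big)_o+\gamma b'\eta_o .
$$
We use \eqref{lambda} to \emph{define} $\lambda$ in terms of $\eta(\cdot,t)$, and we consider the equation
\begin{equation}\label{eta}
D\eta=F(\eta),\qquad F(\eta)=\frac{H-\lambda\re q}{A}.
\end{equation}
If $\eta$ solves \eqref{eta}, then $D\omega$ and $\lambda$ have the same derivative and both vanish at $x=0$. Hence $D\omega=\lambda$, and $w$ solves \eqref{contour}.

\medskip\noindent\textbf{Step 3. The principal part of $F$.} We write $f\approx_j\tilde f$ when
$$
\|\sigma^{-1/4}(f-\tilde f)\|_{H^j}\le C\sa\|\sigma^{3/4}\eta\|_{H^k}+C_* .
$$
By \eqref{M} and \eqref{mu}, any function which is $O_j(\cE+\mu)$ is $\approx_j0$. Lemma \ref{velocity} and \eqref{Aq} give
\begin{align}
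H&=-\sigma(\eta'+2\tau\eta)+O_{k-1}(\cE+\mu),\label{H1}\\
\partial^k(H+2\sigma\tau\eta)&=-\re\big(\bar q_0(U-W)\big)\partial^{k+1}\eta+AB\,\cT\partial^k\eta+O_0(\cE+\mu),\label{H2}
\end{align}
and
$$
S=-\sigma(\eta_e'+2\tau\eta_e)+O_{k-1}(\cE+\mu),\qquad E=\tau+O_{k-1}(\sqrt\al).
$$

The solution of \eqref{lambda} is
$$
\lambda(\xi)=\al\int_{|\xi|}^L\exp\Big(-\al\int_{|\xi|}^yE\Big)S(y)\,dy,
$$
and its kernel is at most $C\al e^{-\al(y-|\xi|)/2}$. Since $\sigma(y)\lesssim\sigma(\xi)$ in this integral,
\begin{equation}\label{lb}
|\lambda|+|\lambda'|\lesssim\sa\sigma+1,\qquad
\|\sigma^{-1/4}\lambda\|_{L^2}\lesssim\|\sigma^{3/4}\eta\|_{H^k}+C_* .
\end{equation}
The factor $\al$ in \eqref{lambda} then gives $\lambda'\approx_{k-1}0$.

For odd $f$ define the even function
$$
Kf(\xi)=\al\int_{|\xi|}^L\frac{\sigma(y)}{\sigma(\xi)}f(y)\,dy .
$$
It solves $(Kf)'=\al\tau Kf-\al f$, and $K$ is bounded for the norm $\|\sigma^{-1/4}\cdot\|_{L^2}$. Thus $\lambda=K(S-(E-\tau)\lambda)$. An integration by parts yields
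$$
K(\sigma\eta_e')=\frac{\al}{\sigma(\xi)}\big[\sigma^2\eta_e\big]_{|\xi|}^L+2\al K(\sigma\tau\eta_e)\approx_00 .
$$
Since also $(K(\sigma\tau\eta_e))'\approx_{k-1}0$, we conclude that
\begin{equation}\label{lK}
\lambda\approx_k-2K(\sigma\tau\eta_e).
\end{equation}

Now define
$$
V=\frac{\re(\bar q_0(U-W))-\lambda\im q_0}{A},\qquad
\cA\eta=-2\sigma\tau\eta+2\tau K(\sigma\tau\eta_e).
$$
By Lemma \ref{velocity}(a), \eqref{mu} and \eqref{lb},
\begin{equation}\label{VB}
|V-\sigma|+|V'|\lesssim\sa\sigma+1,\qquad |B|+|B'|\lesssim\sigma .
\end{equation}
We claim that
\begin{equation}\label{principal}
\partial^jF\approx_0(-V\partial+B\cT)\partial^j\eta+\partial^j\cA\eta,\qquad 0\le j\le k .
\end{equation}
For $j<k$ this follows from \eqref{Aq}, \eqref{H1} and \eqref{lK}, because $(V-\sigma)\partial^{j+1}\eta\approx_00$ and, by \eqref{ell}, $B\cT\partial^j\eta\approx_00$. For $j=k$ we use \eqref{H2}. A derivative falling on $1/A$ gains a factor $\sqrt\al$. In the product $\lambda(\im q_0)\eta'/A$, all the terms of Leibniz's formula are $\approx_00$ except the one with $\partial^{k+1}\eta$, which is included in $V$. This proves the claim.

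We next combine these derivatives in a single unknown,
$$
\zeta=\sigma^{1/4}P\eta,\qquad P=(1-\ep^2\partial^2)^{k/2}.
$$
The inverse of $1-\ep^2\partial^2$ is convolution with $e^{-|r|/\ep}/2\ep$, and $\sigma$ varies slowly. Therefore
\begin{equation}\label{P}
\sum_{j\le k}\ep^j\|\sigma^{s}\partial^j\eta\|_{L^2}\lesssim\|\sigma^sP\eta\|_{L^2},\qquad s=\tfrac14,\ \tfrac34 .
\end{equation}
Let $K_1f=\sigma^{-1/4}K(\sigma^{1/4}f)$ and
\begin{equation}\label{L}
\cL_\eta\zeta=D\zeta+V\zeta'-B\cT\zeta+2\sigma\tau\zeta-2\tau\sigma^{1/2}K_1(\sigma^{1/2}\tau\zeta_e).
\end{equation}
Equation \eqref{eta} is equivalent to $\cL_\eta\zeta=R(\eta)$, where
$$
R(\eta)=\sigma^{1/4}PF(\eta)+[D,\sigma^{1/4}P]\eta+(\cL_\eta-D)\zeta
$$
contains no time derivative of $\eta$. We have
\begin{equation}\label{R}
\|\sigma^{-1/2}R(\eta)\|_{L^2}\le(C\ep+C_\ep\sqrt\al)\|\sigma^{1/2}\zeta\|_{L^2}+C_* .
\end{equation}

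Indeed, in view of \eqref{principal} and \eqref{P}, only commutators remain to be estimated. The coefficients of $[D,\sigma^{1/4}P]$ are $O(\mu\sigma^{1/4})$, and $\mu\le\al\sigma$. Commuting $\sigma^{1/4}$ with $V\partial$ or $B\cT$ gains a factor $\al$. In $[P,\sigma\tau]\eta$ at least one factor $\ep\partial$ falls on $\sigma\tau$, which gains $\ep$. The last commutator is
$$
(P-1)\big(\tau K(\sigma\tau\eta_e)\big)-\tau K\big(\sigma\tau(P-1)\eta_e\big).
$$
In the first term, each derivative falls either on $\tau$, gaining $\ep$, or on $K(\sigma\tau\eta_e)$, gaining $\al$. In the second, write $(P-1)\eta_e=\ep f'$, where $f$ is a combination of the $\ep^j\partial^j\eta_e$ with $j<k$. Integrating by parts inside $K$ leaves the factor $\ep$, and boundary terms which carry a factor $\al$. This proves \eqref{R}.

\medskip\noindent\textbf{Step 4. The linear problem.} The coefficient $2\sigma\tau$ in \eqref{L} damps the outgoing edge $\xi>0$ and amplifies the incoming edge $\xi<0$. We therefore impose no initial or final condition. Put
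$$
\rho=\sigma+\frac1T,\qquad
\|\zeta\|_X=\operatorname*{ess\,sup}_t\|\zeta\|_{L^2(I_t)}+\|\rho^{1/2}\zeta\|_{L^2(\Sigma)} .
$$

\begin{lemma}\label{linear}
Let $\cL$ be the operator \eqref{L}, with coefficients $V$ and $B$ satisfying \eqref{VB} for almost every $t$. If $\al$ and $T$ are small, then for every $f$ with $\rho^{-1/2}f\in L^2(\Sigma)$ there is a distributional solution of $\cL\zeta=f$ on $\Sigma$ with
$$
\|\zeta\|_X\le C\|\rho^{-1/2}f\|_{L^2(\Sigma)} .
$$
Any solution with $\|\zeta\|_X<\infty$ is continuous in $t$ with values in $L^2_{loc}$.
\end{lemma}

Proof of the lemma: Let $\varphi\in C_c^\infty(\Sigma)$. We use the multiplier
$$
m=\tau+\frac1{10}\Big(\frac tT-\frac12\Big),\qquad |m-\tau|\le\frac1{20},
$$
and estimate $\langle\cL^*\varphi,m\varphi\rangle=\langle\varphi,\cL(m\varphi)\rangle$ term by term.

By \eqref{inner} we have $\sigma\tau'=2\sigma(1-\tau^2)+O(\sa\sigma+1)$, where the $1$ accounts for the outer zone. The divergence of $D+V\partial$ is $\gamma b'+V'=O(\sa\sigma+1)$. Hence
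$$
\langle\varphi,(D+V\partial)(m\varphi)\rangle=\int_\Sigma\Big(\frac1{20T}+\sigma(1-\tau^2)+O(\sa\sigma+1)\Big)\varphi^2 .
$$
The kernel of $\cT$ is odd. After symmetrization it is multiplied by $B(\xi)m(y)-B(y)m(\xi)=O(\sigma|\xi-y|)$, so \eqref{ell} gives
$$
|\langle\varphi,B\cT(m\varphi)\rangle|\lesssim\al\int_\Sigma\sigma\varphi^2 .
$$
Next, $2\sigma\tau m\ge2\sigma\tau^2-\sigma|\tau|/10$.

Finally, by \eqref{sigma}, the kernel of $K_1$ is at most $(1+C\al)\al e^{-5\al(y-|\xi|)/4}$. The norm of $K_1$ on odd $L^2$ functions is thus at most $\frac45+C\al$. Since $\sigma\tau^2$ is even and $|m|\le\frac{21}{20}+C\sqrt\al$, the last term of \eqref{L} contributes, in absolute value, at most
$$
\Big(\frac{42}{25}+C\sqrt\al\Big)\int_\Sigma\sigma\tau^2\varphi^2 .
$$

Adding up, and using $|\tau|\le1+C\sqrt\al$, the coefficient of $\sigma\varphi^2$ is at least
$$
1+\tau^2-\frac1{10}-\frac{42}{25}\tau^2-C\sqrt\al\ \ge\ \frac{11}{50}-C\sqrt\al\ \ge\ \frac15 .
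$$
For $T$ small the $O(1)$ terms are absorbed by $1/(40T)$. It follows that
$$
\|\rho^{1/2}\varphi\|_{L^2(\Sigma)}\le C\|\rho^{-1/2}\cL^*\varphi\|_{L^2(\Sigma)} .
$$
The Hahn--Banach theorem, applied to the functional $\cL^*\varphi\mapsto\langle f,\varphi\rangle$, gives a solution with $\|\rho^{1/2}\zeta\|_{L^2(\Sigma)}\le C\|\rho^{-1/2}f\|_{L^2(\Sigma)}$.

It remains to obtain the bound that is uniform in time. Let $\zeta_n=\psi(\re w_0+n)\zeta$, where $\psi$ is smooth, equal to $0$ on $(-\infty,0]$ and equal to $1$ on $[1,\infty)$. Over compact time intervals $\zeta_n$ has compact support in $\Sigma$. It solves
$$
D\zeta_n+V\zeta_n'-B\cT\zeta_n=f_n,\qquad
\|\rho^{-1/2}f_n\|_{L^2(I_t)}\lesssim\|\rho^{1/2}\zeta\|_{L^2(I_t)}+\|\rho^{-1/2}f\|_{L^2(I_t)},
$$
uniformly in $n$. The coefficients are Lipschitz along $I_t$, and $\cT$ is a derivative composed with an $L^1$ convolution. Mollification along $I_t$ and Friedrichs' commutator lemma therefore show that $\zeta_n$ is continuous in $t$ with values in $L^2$, also at the zeros of $g$, and that
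$$
\Big|\frac d{dt}\|\zeta_n\|^2_{L^2(I_t)}\Big|\lesssim\|\rho^{1/2}\zeta\|^2_{L^2(I_t)}+\|\rho^{-1/2}f\|^2_{L^2(I_t)} .
$$
Since $\rho\ge1/T$, the time average of $\|\zeta_n\|^2_{L^2(I_t)}$ is at most $C\|\rho^{1/2}\zeta\|_{L^2(\Sigma)}^2$. We integrate in time and let $n\to\infty$. \hfill$\square$

\medskip\noindent\textbf{Step 5. The nonlinear problem.} Lemma \ref{linear} gives no uniqueness, so we use the fixed point theorem of Fan and Glicksberg \cite{Glicksberg}. It states that a set-valued self-map of a nonempty compact convex subset of a Hausdorff locally convex space has a fixed point if its graph is closed and its values are nonempty and convex.

Let $\mathcal X$ be the set of $\zeta$ such that $\|\zeta\|_X\le\al$ and
\begin{equation}\label{time}
|\langle D\zeta,\varphi\rangle|\le\|\rho^{1/2}\varphi\|_{L^2(\Sigma)}+\|\rho^{1/2}\varphi'\|_{L^2(\Sigma)}
\qquad\text{for all }\varphi\in C_c^\infty(\Sigma).
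\end{equation}
It is nonempty and convex, and it is compact and metrizable in the weak topology of $L^2(\Sigma,\rho)$. For $\tilde\zeta\in\mathcal X$, the function $\tilde\eta=P^{-1}(\sigma^{-1/4}\tilde\zeta)$ satisfies \eqref{ball}, by \eqref{P}, once $C_\ep\al\le\al^{3/4}$. Define
$$
\Phi(\tilde\zeta)=\big\{\zeta\in\mathcal X:\ \cL_{\tilde\eta}\zeta=R(\tilde\eta)\ \text{ on }\Sigma\big\}.
$$
This set is convex. By Lemma \ref{linear} and \eqref{R}, the equation has a solution with
$$
\|\zeta\|_X\le(C\ep+C_\ep\sqrt\al)\,\al+C_*\sqrt T .
$$
Choosing $\ep$, $\al$ and $T$ small, in this order, makes the right-hand side at most $\al$. The equation then implies \eqref{time}, even with an extra factor $C\al$. Hence $\Phi(\tilde\zeta)$ is nonempty.

To see that the graph is closed, let $\tilde\zeta_n\rightharpoonup\tilde\zeta$ and $\zeta_n\rightharpoonup\zeta$, with $\zeta_n\in\Phi(\tilde\zeta_n)$. By \eqref{time}, the $\tilde\zeta_n$ are equicontinuous in time with values in $H^{-1}_{loc}$. So $\tilde\eta_n\to\tilde\eta$ in $H^{k-1}(I_t)\subset C^2(I_t)$ for every $t$ with $g_T(t)\ne0$. For those $t$, the coefficients $V$ and $B$ converge in $C^1(I_t)$, and $F$ converges uniformly. All these functions are uniformly bounded on compact subsets of $\Sigma$, as are $V'$ and $B'$. By dominated convergence, $\cL^*_{\tilde\eta_n}\varphi\to\cL^*_{\tilde\eta}\varphi$ strongly in $L^2(\Sigma,\rho^{-1})$, and $R(\tilde\eta_n)\to R(\tilde\eta)$ in distributions. Thus $\zeta\in\Phi(\tilde\zeta)$.

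We obtain a fixed point $\zeta\in\Phi(\zeta)$. The corresponding $\eta$ solves \eqref{eta} on every interval where $g_T\ne0$. It is continuous on $\Sigma$ and satisfies \eqref{ball} at all times. Moreover $|D\eta|=|F|\lesssim\sigma$, so $\eta$ extends to $t=0$ and $t=T$.

\medskip\noindent\textbf{Step 6. The patches.} The curve $w$ is $O(\sqrt\al)$-close to $w_0$ in $C^2$, so it is embedded in $\C/i\pi\Z$.

If $g_T(t)>0$, then $w$ is periodic and $\im w$ stays within $O(\sqrt\al)$ of $[0,\pi/2]$. The curves $\pm e^w$ bound two disjoint Jordan domains, which gives (i). If $g_T(t)<0$, then $w$ increases by $i\pi$ over one period. The two arcs $\pm e^w$ form one Jordan curve around the origin, which gives (ii).

In both cases $|Z|\simeq e^{|\xi|-L}$, and $e^{-L}=|g_T|^{4/\al}$. The curvature equals $\im(q+q'/q)/|qZ|$. Its numerator is bounded, and equals $\pm1+O(\sqrt\al)$ at $\xi=0$. This proves the two quantitative statements.

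If $g_T(t)=0$, then \eqref{ball} gives $|\eta|+|\eta'|\lesssim e^{-\al|x|/4}$. So $\omega'\to0$, and the even function $\omega$ has the same limit $\omega_\infty$ at both ends. The two ends of $e^w$ reach the origin as $C^1$ arcs with directions $\omega_\infty$ and $\omega_\infty+\pi/2$. This gives (iii).

Between the zeros of $g$ the contour equation holds classically, so $\mathbf 1_{\Omega(t)}$ solves \eqref{gsqg}. The area and the energy are constant there, because $u$ is divergence free and tangent to the level sets of $|\cdot|^{-\al}*\theta$. At a zero of $g$ the function $w$ is continuous in $t$, locally uniformly in $x$, and the part $|x|>n$ of the boundary lies in a disc of radius $Ce^{-n}$. Hence $\mathbf 1_{\Omega(t)}$ is continuous in $L^1$. The weak formulation and the conservation laws therefore hold on all of $[0,T]$.

Finally let $g$ be arbitrary. By Sard's theorem there are constants $c_n\to0$ such that $g+c_n$ has finitely many zeros. The construction applies to all these functions with the same $T$. The solutions $\eta_n$ satisfy \eqref{ball} and $|D\eta_n|\lesssim\sigma$. By the Arzel\`a--Ascoli theorem, a subsequence converges locally uniformly in the charts of the surface associated with $g$. The limit $\eta$ is continuous and satisfies \eqref{ball} at every time.

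The description above used only these two properties, so it applies to the sets $\Omega(t)$ defined by $\eta$. Moreover $\mathbf 1_{\Omega_n(t)}\to\mathbf 1_{\Omega(t)}$ in $L^1$ for every $t$, and the velocities converge uniformly. The weak formulation and the conservation laws pass to the limit, and so does the contour equation where $g\ne0$. \hfill$\square$

\section{Bounds for the fluid velocity near the saddle}

In this section we prove Lemma \ref{velocity}. On the line, the terms coming from the outer zone are absent and the upper limit $L$ is $\infty$.

\medskip
Proof: Fix $\xi_0$, consider $|\xi-\xi_0|<1/4$, and put $\sigma_0=\sigma(\xi_0)$ and $M=\cM[\eta](\xi_0)$. Adding an imaginary constant to $w$ changes neither $U$ nor $N$. We may therefore write
$$
w=w_0+p,\qquad p=iq_0\eta+i(\omega-\omega(\xi_0)).
$$
We have $|p|+|p'|\lesssim\sqrt\al$ everywhere. On $(\xi_0-1,\xi_0+1)$, both $p$ and $p'-iq_0\eta'$ have $H^k$ norm $O([\eta](\xi_0))$. Using $\omega'=-\al\eta_o$ and Fubini's theorem, we also find
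\begin{equation}\label{pM}
\int_I\Big(e^{-2||y|-|\xi_0||}+\al e^{-\al(|y|-|\xi_0|)}\mathbf 1_{|y|>|\xi_0|}\Big)\big(|p|+|p'|\big)\,dy\lesssim M .
\end{equation}
For each curve $w_0+sp$ with $0\le s\le1$, the difference $\delta$ of its values at $y$ and $\xi$ satisfies
$$
\re\delta=|y|-|\xi|+O(1),\qquad \operatorname{dist}(\delta,i\pi\Z)\gtrsim\min\{1,\operatorname{dist}_I(y,\xi)\}.
$$

At a fixed positive distance from $i\pi\Z$, Taylor's formula gives, with all derivatives,
$$
G(\delta)=O(\al e^{2\re\delta})\quad(\re\delta\le0),\qquad
G(\delta)-G_\infty(\delta)=O(\al e^{-2\re\delta})\quad(\re\delta\ge0),
$$
where
$$
G_\infty(\delta)=\frac\al2e^{-\al\re\delta}\big(1+e^{2i\im\delta}\big).
$$
Let $Y=|\xi_0|+1$. We split $U=U_1+U_2+U_3$ by replacing $G$, respectively, with
$$
\chi(y-\xi)G,\qquad (1-\chi(y-\xi))G-\mathbf 1_{|y|>Y}G_\infty,\qquad \mathbf 1_{|y|>Y}G_\infty .
$$

\medskip\noindent\textbf{The term $U_2$.} Its kernel is $O(\al e^{-2||y|-|\xi_0||})$, together with all derivatives in $\xi$ and $\delta$. Thus $U_2$ is a smooth function of $(\xi,w(\xi))$, and no $\xi$-derivative falls on $w(y)$ or $q(y)$. By \eqref{pM},
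\begin{equation}\label{U2}
U_2[w_0]=O_k(\al\sigma),\qquad U_2[w]-U_2[w_0]=O_k(\al\sigma\cM[\eta]).
\end{equation}

\medskip\noindent\textbf{The term $U_3$.} We have $U_3=s_0+s_1e^{-2i\im w(\xi)}$, with the two numbers
$$
s_n[w]=\frac\al2\int_{|y|>Y}e^{-\al\re w+2in\im w}\,q\,dy,\qquad n=0,1 .
$$
The outer zone contributes $O(\al)$ to these integrals and to their variations. In the inner zone \eqref{inner} gives
$$
|\im q_0|+|\tau-\operatorname{sgn}y|\lesssim\sqrt\al+e^{-2|y|},\qquad e^{2i\im w_0}q_0=1+O(\sqrt\al).
$$
Since $\sigma\tau$ is odd and $\sigma'=-\al\tau\sigma$, it follows that
\begin{equation}\label{s0}
s_0[w_0]=O(\sa\sigma_0+1),\qquad s_1[w_0]=\sigma_0+O(\sa\sigma_0+1).
\end{equation}

We claim that
\begin{equation}\label{s1}
s_n[w]-s_n[w_0]=O(\sa\sigma_0M+1),\qquad n=0,1 .
\end{equation}
The terms of order at least two in $p$ are bounded by $C\al\int_{|y|>Y}\sigma|p|(|p|+|p'|)\lesssim\sa\sigma_0M$. The linear part is
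$$
\frac\al2\int_{|y|>Y}\sigma e^{2in\im w_0}\Big((-\al\re p+2in\im p)\,q_0+p'\Big)dy .
$$
We integrate $p'$ by parts. This produces boundary terms $O(\al\sigma_0M)$ and the factor $\al\tau-2in\im q_0$, which is $O(\sqrt\al+e^{-2|y|})$ in the inner zone. By \eqref{pM}, the only term not yet of the size claimed occurs for $n=1$. Up to errors of that size it equals
$$
i\al\int_{|y|>Y}\sigma\im p\,dy=2i\al\int_Y^L\sigma\big(\tau\eta_o+\omega-\omega(\xi_0)\big)\,dy .
$$
Here the choice of $\omega$ enters, through the identity
$$
\big(\sigma(\omega-\omega(\xi_0))\big)'=-\al\sigma\big(\eta_o+\tau(\omega-\omega(\xi_0))\big).
$$
The two integrands agree except for the position of the factor $\tau$, and replacing $\tau$ by $1$ costs $O(\sa\sigma_0M+1)$. What remains is
$$
-2i\big[\sigma(\omega-\omega(\xi_0))\big]_Y^L=O(\al\sigma_0M+1).
$$
This proves \eqref{s1}.

Put $U_f=U_2+U_3$. Near $\xi_0$ we have $\im p=\tau\eta+O_k(\al[\eta])$. Combining \eqref{inner} with \eqref{U2}--\eqref{s1}, we obtain
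\begin{equation}\label{Uf}
U_f[w]=\sigma q_0+O_k(\sa\sigma+1),\qquad
U_f[w]-U_f[w_0]=-2i\sigma\tau q_0\eta+O_k(\cE).
\end{equation}
If $\xi_0$ is within distance $2$ of the outer zone, then $\sigma_0\simeq1$ and \eqref{Uf} only asserts that these terms are $O_k(1)$, which is clear.

Now $p'=iq_0\eta'+iq_0'\eta+i\omega'$. Moreover $\re(\bar q_0'q_0)=O_k(\sqrt\al)$ and $\omega'=O_k(\al[\eta])$. Hence \eqref{Uf} yields
\begin{equation}\label{Nf}
\im(\bar qU_f[w])-\im(\bar q_0U_f[w_0])=-\re(\bar q_0U_f[w])\,\eta'-2\sigma\tau\eta+O_k(\cE).
\end{equation}
The coefficient $\re(\bar q_0U_f[w])$ equals $\sigma+O_k(\sa\sigma+1)$, and its derivative is $O_{k-1}(\sa\sigma+1)$. So \eqref{Nf} gives (b) and (c) for this part of the velocity.

\medskip\noindent\textbf{The term $U_1$.} Write $y=\xi+r$ and $\delta=rQ$, where $Q=\int_0^1q(\xi+sr)\,ds$. With $\widetilde Q=(e^{rQ}-1)/r$ we have
$$
G(\delta)=e^\delta\big(\ell(r)\Psi_1+\al\Psi_2\big),\qquad
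\Psi_1=\frac{|\widetilde Q|^{-\al}}2,\qquad
\Psi_2=\frac{|\widetilde Q|^{-\al}-|1+e^{rQ}|^{-\al}}{2\al}.
$$
The functions $\Psi_1$ and $\Psi_2$ are real and smooth in $(r,Q)$, uniformly in $\al$. By \eqref{ell}, $U_1$ and $U_1'$ are $O(\al\sigma)$. Together with \eqref{Uf}, this proves (a).

The contribution of $U_1$ to $N$ is
$$
N_1=e^{-\al\re w}\int\chi(r)\big(\ell(r)\Psi_1+\al\Psi_2\big)\im\big(\bar q(\xi)e^{rQ}q(\xi+r)\big)\,dr .
$$
We differentiate at most $k$ times and subtract the same expression for $w_0$. Consider first a term in which $q(\xi)$, $q(\xi+r)$ and $Q$ each carry at most $k-1$ derivatives. At most one factor has to be estimated in $L^2$, and the others are bounded by Sobolev embedding. We replace the factors by those of $w_0$ one at a time, and use Minkowski's inequality and \eqref{ell}. Such terms contribute $O_0(\al\sigma[\eta])$. This completes the proof of (b).

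For (c), three terms remain. The first contains
$$
\partial^kQ=\frac{\partial^{k-1}q(\xi+r)-\partial^{k-1}q(\xi)}{r}.
$$
Its coefficient vanishes at $r=0$, because both $\im(\bar q(\xi)e^{rQ}q(\xi+r))$ and $\partial_Qe^{rQ}$ do. After division by $r$, the coefficient is bounded and depends in a Lipschitz way on $q\in C^1$. So this term is again $O_0(\al\sigma[\eta])$.

The second contains $\partial^k\bar q(\xi)$. Since $\partial^k(q-q_0)=iq_0\partial^{k+1}\eta+O_0([\eta])$, it contributes
$$
-\re(\bar q_0U_1[w])\,\partial^{k+1}\eta+O_0(\al\sigma[\eta]).
$$

The third contains $\partial^kq(\xi+r)$. Up to the same error it contributes
$$
\int\chi(r)\big(\ell(r)m_1(\xi,r)+\al m_2(\xi,r)\big)\,\partial^{k+1}\eta(\xi+r)\,dr,
$$
where
$$
m_j=e^{-\al\re w}\,\Psi_j\,\re\big(\bar q(\xi)e^{rQ}q_0(\xi+r)\big).
$$
The functions $m_j$ and their $r$-derivatives are $O(\sigma)$, and $m_1(\xi,0)=AB$. Freezing $m_1$ at $r=0$ gives $AB\,\cT\partial^k\eta$. In the remainder we integrate by parts in $r$, and \eqref{ell} bounds it by $O_0(\al\sigma[\eta])$. Together with \eqref{Nf}, this proves (c).

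\medskip\noindent\textbf{The unperturbed curves.} Let $w=h_+$, so that $e^{-2i\im w}=q$. Then $s_1$ is real and $s_0=O(\al\sigma_0e^{-2|\xi_0|})$. Hence $\im(\bar qU_3)=O_k(\al\sigma e^{-2|\xi|})$.

The remaining part of $N[h_+]$ is $O_k(\al\sigma)$, which suffices for $|\xi|\le2$. For $|\xi|>2$, observe that $G$ and $G_\infty$ are real on $\R\setminus\{0\}$ and vanish on $\R+i\pi/2$. The integrand of $N$ therefore vanishes if $h_+$ is replaced by its asymptotes, $y$ for $y>0$ and $-y+i\pi/2$ for $y<0$. The curve differs from its asymptotes by $O(e^{-2|y|})$, with all derivatives. The contribution of $U_1+U_2$, and of each of its derivatives, is thus at most
$$
C\al\sigma\int e^{-2||y|-|\xi||}\big(e^{-2|y|}+e^{-2|\xi|}\big)\,dy\lesssim\al\sigma e^{-|\xi|}.
$$
This is the first part of (d).

Finally let $w_0$ be given by \eqref{ref}, with $N[w^\pm]=0$. For $|x|\le7$ we have $\sigma\simeq1$, and the splitting above gives $N[w_0]=O_k(1)$. For $|x|>7$ we compare with the stationary curve $w^\pm-L$. The two integrals differ only where $|y|>L-5$. There the integrand and its first $k$ derivatives in $\xi$ are $O(\al e^{-\al(|y|-L)})$, and the integral of this bound is $O(1)$. This completes the proof of (d) and of the lemma. \hfill$\square$

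\end{document}
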